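# Large Strebel graphs converge to the Brownian sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charbonnier, Eynard and David showed that the topological observables of planar Strebel graphs with equal perimeters converge to the amplitudes of the (3,2) minimal model. They predicted that the graphs themselves converge to the Brownian sphere. We prove this prediction, with the exact scaling constant, and extend it to arbitrary perimeters: the Brownian sphere is the limit if and only if $\max L_i^2/\sum L_i^2\to0$. With one exceptional face, we obtain the Brownian disk or the continuum random tree.

## 1. Introduction

Fix perimeters $L_1\ge\dots\ge L_n>0$. Consider the connected trivalent metric graphs in the oriented sphere, loops and multiple edges allowed, with $n$ labelled faces of perimeters $P_i=L_i$. The Kontsevich measure is
$$\nu=\prod_e d\ell_e\prod_i\delta(P_i-L_i),\tag{1}$$
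summed over combinatorial types. Let $G(L)$ be a sample from the normalised measure, equipped with its path metric and its normalised length measure. We write $aG$ for $G$ with distances multiplied by $a$. Convergence is in law for the Gromov–Hausdorff–Prokhorov (GHP) topology.

### Previous results

Charbonnier, Eynard and David [CED] treat the case where all but finitely many perimeters are equal. They compute the asymptotics of volumes and of Chern-class observables. In their Section 5 they state, without proof, that the graphs should tend to the Brownian map, now called the Brownian sphere. This space is the metric form of pure Liouville quantum gravity [MS].

Convergence to the Brownian sphere is known for other models:

- uniform quadrangulations and related maps (Le Gall [LG], Miermont [Mi]);
- cubic planar graphs without perimeter constraints [AFL, St];
- Weil–Petersson spheres with cusps (Budd and Curien [BC]);
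- bipartite maps with prescribed face degrees, for which Marzouk [Ma] proved a sphere/disk/tree trichotomy.

Tree bijections and distance statistics are known for hyperbolic spheres with boundaries [BMZ, Z]. The integer version of (1) is counted bijectively in [BGM], where continuum limits are left for future work. To my knowledge, no metric scaling limit was known for (1), for any prescribed sequence of perimeters.

### New results

Let $I_0,I_1$ be the modified Bessel functions and put $m(x)=xI_1(x)/(2I_0(x))$. This function increases from $0$ to $\infty$. Define $t,\sigma>0$ by
$$\sum_{i=1}^n m(tL_i)=n,\qquad \sigma^2=\sum_{i=2}^n\Big(\frac{t^2L_i^2}{4}-m(tL_i)\Big).$$
Let $\mathbf B_0$ be the Brownian sphere. For $0<\varrho<\infty$, let $\mathbf B_\varrho$ be the Brownian disk of area 1 and perimeter $\varrho$. Let $\mathbf B_\infty$ be the tree coded by a normalised Brownian excursion.

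**Theorem 1.** Let $L=L^{(n)}$ be any sequence of perimeter vectors, with $n\to\infty$.

1. The spaces $(\|L\|_1\|L\|_2/n)^{-1/2}G(L)$ are tight. Every subsequential limit has positive diameter almost surely.
2. If $L_2/\|L\|_2\to0$ and $tL_1/(2\sigma)\to\varrho\in[0,\infty)$, then $t\sqrt{3/(2\sigma)}\,G(L)\to\mathbf B_\varrho$.
3. If $tL_1/(2\sigma)\to\infty$, then $\sqrt{t/L_1}\,G(L)\to\mathbf B_\infty$.
4. Some deterministic rescaling of $G(L)$ converges to the Brownian sphere if and only if $L_1/\|L\|_2\to0$.

**Corollary (the model of [CED]).** Let $u_c=2.5844\ldots$ solve $uI_1(u)=2I_0(u)$. Then
$$\Big(\frac{9u_c^4}{(u_c^2-4)\,n}\Big)^{1/4}G(1,\dots,1)\longrightarrow\mathbf B_0 .$$
If one perimeter is replaced by $\lambda\sqrt n$, the limit is $\mathbf B_\varrho$ with $\varrho=\lambda u_c/\sqrt{u_c^2-4}$.

Indeed, in both cases $t\to u_c$ and $\sigma^2\sim n(u_c^2-4)/4$.

The theorem concerns the metric and the measure in genus zero. It makes no claim about higher genus or the conformal embedding.

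### Method and credit

Graphs with a vertex of degree one are encoded by trees (§3). This is the ribbon-graph form of the cut-locus constructions of Schaeffer and of [BDG, BC, BMZ]; the same pairs of simplices appear in [BMZ]. Following [Ma], we control labels through the Łukasiewicz path (§6). We identify the limit by a variant of Le Gall's re-rooting argument [LG] (§7).

Strebel graphs have no vertex of degree one. We create such vertices by a measure-preserving surgery on the smallest faces (§5).

Throughout, $c$ and $C$ are positive constants independent of $n$, and $n$ is large.

## 2. Quoted results

**Volumes.** Kontsevich's theorem [K], in the normalisation of [CED, §§2–3], says that the mass of (1) is
$$\frac{N!}{2}\sum_{d_1+\dots+d_n=N}\ \prod_i\frac{(L_i/2)^{2d_i}}{d_i!^2},\qquad N=n-3.\tag{2}$$

**The limit spaces** [LG, BM, Al]. For a continuous function $f$ on a circle, put
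$$d_f(s,s')=f(s)+f(s')-2\max\big(\min\nolimits_Jf,\ \min\nolimits_{J'}f\big),$$
where $J,J'$ are the two arcs between $s$ and $s'$.

For $\varrho<\infty$, let $X$ be a Brownian first-passage bridge from $0$ to $-\varrho$ of duration 1. For $\varrho=0$ this means a normalised excursion. Let $\underline X$ be its running minimum. Given $X$, let $Z^0$ be centred Gaussian with covariance $\min_{[s,s']}(X-\underline X)$. With $b$ an independent standard Brownian bridge, set
$$Z_s=Z^0_s+\sqrt{3\varrho}\;b(-\underline X_s/\varrho),$$
omitting the last term if $\varrho=0$. Let $D^*$ be the largest pseudometric on $[0,1]$ that is at most $d_Z$ and vanishes whenever $X_s=X_{s'}=\min_{[s,s']}X$. For $\varrho=\infty$, put $Z=b$ and $D^*=d_Z$.

Then $\mathbf B_\varrho$ is the quotient of $([0,1],D^*,\mathrm{Leb})$. For independent uniform $U,U'$, the re-rooting identity holds:
$$D^*(U,U')\overset{\rm law}=Z_U-\min Z.\tag{3}$$

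**Forests.** Fix $M$ labelled vertices with outdegrees $d_u$ summing to $M-k$, where $k\ge1$. By the cycle lemma, they form $k(M-1)!$ plane forests with $k$ ordered trees. Moreover, the depth-first order $v_0,\dots,v_{M-1}$ of a uniform forest is a random cyclic shift of a uniform ordering.

Put $W_j=\sum_{i<j}(d_{v_i}-1)$. If $\sum d_u(d_u-1)\sim\sigma^2$, $\max d_u=o(\sigma)$ and $k/\sigma\to\varrho<\infty$, then [Ma]
$$(W_{\lfloor Ms\rfloor}/\sigma)_{0\le s\le1}\to X\quad\text{in law, for the uniform norm.}\tag{4}$$

**Sampling without replacement.** Order real numbers $y_1,\dots,y_M$ uniformly and extend the sequence periodically. On a fixed window of $\delta M\le4M$ consecutive positions, the largest absolute partial sum has $L^q$ norm at most
$$C_q\Big(\delta\,\big|\textstyle\sum y_u\big|+\sqrt\delta\,\|y\|_2+\|y\|_\infty\Big),\qquad q\ge2.\tag{5}$$
To see this, cut the window into boundedly many pieces of length at most $M/2$. On each piece, the $j$-th centred partial sum divided by $M-j$ is a martingale. Apply Doob's inequality, Hoeffding's comparison with independent sampling [H], and Rosenthal's inequality.

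A cyclic shift at most doubles the maximum of the centred partial sums. So, in a uniform forest,
$$\max_j\Big|\sum_{i<j}y_{v_i}-\frac jM\sum_uy_u\Big|=O_P(\|y\|_2).\tag{6}$$

**Local limit theorem** (see [P]). If $Y$ is a sum of independent Bernoulli variables, with variance $B^2$, then
$$\sup_l\Big|B\,\mathbb P(Y=l)-(2\pi)^{-1/2}e^{-(l-\mathbb EY)^2/2B^2}\Big|\le C/B.\tag{7}$$

## 3. The tree encoding

We write $x$ for the perimeter vector; eventually $x=tL$. Let $\mathcal G_p(x)$ be the set of graphs as in §1, but with $p$ additional labelled vertices of degree one, called *tips*. Give it the measure (1), and let $G_p(x)$ be a normalised sample. If $p\ge1$, call the first tip $o$.

A *decorated tree* is a plane tree whose vertices are the $n$ faces and the $p-1$ other tips, the tips being leaves. Each corner of the tree at a face $i$ carries two positive numbers, a *descent* and an *ascent*. The descents at $i$ sum to $x_i/2$, and so do the ascents. We write $d_i+1$ for the degree of $i$.

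Go around the tree, and at each such corner make the descent and then the ascent at unit speed. This gives a function $\Lambda$ on a circle of length $\sum x_i$, defined up to an additive constant.

Let $\xi_1,\dots,\xi_n$ be independent, with
$$\mathbb P(\xi_i=d)=\frac{(x_i/2)^{2d}}{d!^2\,I_0(x_i)}.$$

**Proposition 2.** Let $p\ge1$, $n\ge3$ and $N=n+p-3$. Up to null sets, $\mathcal G_p(x)$ is in bijection with the decorated trees. Its mass is given by (2), with $L=x$ and this $N$. For $G_p(x)$:

- $(d_i)$ has the law of $(\xi_i)$ conditioned on $\sum\xi_i=N$;
- given the degrees, the tree is uniform;
- given the tree, the $2n$ vectors of ascents and descents are independent and uniform on their simplices.

There is a map $\pi$ from the circle onto the graph that sends the uniform measure to the normalised length measure. It takes the same value at the two passages along any tree edge, and
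$$\operatorname{dist}(o,\pi(s))=\Lambda(s)-\min\Lambda,\qquad \operatorname{dist}(\pi(s),\pi(s'))\le d_\Lambda(s,s').\tag{8}$$

*Proof.* **Geodesics are unique.** In a linear form $\sum a_iP_i$, the coefficient of an edge is the sum of the $a_i$ on its two sides. All vertex degrees are odd. So if all edges at a vertex have coefficient zero, then $a_i=0$ for all faces around it. In particular, the $P_i$ are linearly independent.

Suppose some vertex has two geodesics to $o$, and choose such a vertex $v$ closest to $o$. The geodesics agree from $o$ to a vertex $u\ne o$, and then follow internally disjoint paths to $v$.

The difference of the lengths of these paths is not of the form $\sum a_iP_i$. If it were, all edges at the vertex preceding $u$ would have coefficient zero. The two outgoing edges at $u$ would then have equal coefficients, whereas their coefficients are $1$ and $-1$. Hence this difference vanishes only on a null set, for every $x$.

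**Cutting.** The geodesics from the vertices to $o$ now form a spanning tree. Each of the other $n-1$ edges has one interior maximum of the *height* $\operatorname{dist}(o,\cdot)$. The duals of these edges form a tree on the faces. Attach each tip other than $o$ to the face containing it.

Along the boundary of a face, the height has slopes $\pm1$. Its local maxima correspond exactly to the tree edges at that face. This defines the decoration.

Cutting the graph at the $n-1$ interior maxima gives a metric tree. Let $\pi$ be its contour, which runs over each edge twice. The height along $\pi$ is $\Lambda-\min\Lambda$, and the metric of the cut tree is $d_\Lambda$. The assertions about $\pi$ follow.

**The inverse.** At a face with $d_i\ge1$, the height difference between two distinct turning points has no atom. The difference between two local minima of $\Lambda$ is a sum of independent terms along a path in the tree. At least one term is of this kind, because the tree has at least three vertices. So the local minima almost surely have distinct values.

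Thus $\Lambda$ codes a plane metric tree with degrees 1 and 3, rooted at a leaf $o$. For each edge of the decorated tree joining two faces, glue the two corresponding leaves. The pairing is noncrossing, so the result lies in $\mathcal G_p(x)$. Glued points have equal heights, so heights remain distances to $o$. The two constructions are therefore inverse.

**The measure.** Use as coordinates the heights of the vertices other than $o$ and of the cut points. The length of an uncut edge is the difference of its endpoint heights. The length of a cut edge is twice the height of its cut point minus its endpoint heights. The Jacobian is thus $2^{n-1}$.

Since the faces are arranged in a tree, Lebesgue measure on heights modulo translation factorises over the faces. A face with ascents $a_j$ and descents $a'_j$ contributes
$$\prod_j da_j\,da'_j\ \delta\big(\textstyle\sum a_j-\sum a'_j\big)\,\delta\big(\sum a_j+\sum a'_j-x_i\big).$$
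This is uniform on the pair of simplices, with mass $\frac12(x_i/2)^{2d_i}/d_i!^2$. By the forest count in §2, there are $N!$ plane trees with any given degrees. The proposition follows. ∎

## 4. The degrees

Call a sequence of vectors $x_1\ge\dots\ge x_n>0$ *admissible* if $\sum m(x_i)=n+O(1)$. Here $n$ may run through any infinite set of integers. Put
$$S=\|x\|_2,\qquad Q^2=\sum_{i\ge2}x_i^2,\qquad\sigma^2=\sum_{i\ge2}\big(x_i^2/4-m(x_i)\big).$$
An admissible sequence has *type* $\varrho\in[0,\infty]$ if $x_2=o(S)$ and $x_1/(2\sigma)\to\varrho$. Its scale is
$$\gamma=\sqrt{2\sigma/3}\quad(\varrho<\infty),\qquad\gamma=\sqrt{x_1}\quad(\varrho=\infty).$$
From now on $x$ is admissible and $p$ is fixed.

We have $\mathbb E\xi_i=m(x_i)$. The identity $d^2\,\mathbb P(\xi_i=d)=\frac{x_i^2}4\mathbb P(\xi_i=d-1)$ gives
$$\mathbb E\xi_i^2=\frac{x_i^2}4,\qquad \mathbb E\,\xi_i(\xi_i-1)=\mathbb E\,\frac{x_i^2\,\xi_i}{4(\xi_i+1)}=\frac{x_i^2}{4}-m(x_i).\tag{9}$$

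Recall that $I_0(x)=\prod_l(1+x^2/j_l^2)$, where $j_l\asymp l$ are the positive zeros of $J_0$. Hence $\xi_i$ is a sum of independent Bernoulli variables with parameters $x_i^2/(x_i^2+j_l^2)$. Its mean and variance are both of order $\min(x_i,x_i^2)$, and its variance is at most its mean. By (9), $2m(x_i)\le x_i\le2m(x_i)+1$. Therefore
$$2n-O(1)\le\sum x_i\le3n+O(1),\qquad 3n\le S^2\le 16n^2,\qquad x_i\le7\ \text{ for }i\ge n/2.\tag{10}$$

Next,
$$\sigma^2+x_1\ge\sum_i\mathbb E(\xi_i-1)_+=\sum_i\mathbb P(\xi_i=0)+O(1)\ge cn.$$
This gives
$$4\sigma^2\le Q^2,\qquad Q^2+n\le C(\sigma^2+x_1),\qquad S\asymp\sigma+x_1.\tag{11}$$
We record three consequences.

- In every type, $\gamma\asymp\sqrt S$ and $Q^2\le x_2\sum x_i=o(n^2)$.
- In type $\varrho<\infty$, we have $\sigma\asymp S=o(n)$.
- If $x_1/\sigma\to\infty$, then $Q+\sqrt n=o(S)$. In particular the sequence has type $\infty$.

For any $p\ge0$, let $(d_i)$ be $(\xi_i)$ conditioned on $\sum\xi_i=N=n+p-3$. Put $B^2=\sum\operatorname{Var}\xi_i\asymp n$. By (7), the conditioning event has probability asymptotic to $(2\pi B^2)^{-1/2}$. Applying (7) also to the sum over the remaining indices gives:

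**(a)** If $\sum_{i\in J}\operatorname{Var}\xi_i\le\frac23B^2$, then the law of $(d_i)_{i\in J}$ has density at most $C$ with respect to that of $(\xi_i)_{i\in J}$.

**(b)** If $x_j\le7$, then $\mathbb P(d_j=0)=1/I_0(x_j)+o(1)$ and $\mathbb Ed_j=O(1)$.

Call a face *bad* if $x_i>8(d_i+1)$, and set $w_i=1+x_i^2\mathbf 1_{\{i\text{ bad}\}}$.

**Lemma 3.** For each $\varepsilon>0$ there is $A$ such that, with probability at least $1-\varepsilon-o(1)$,
$$|d_i-x_i/2|\le A\big(\sqrt{x_i\log n}+\log n\big)\quad\text{for all }i,\tag{12}$$
$$\sum_{i\ge2}d_i^2\le AQ^2,\qquad\sum_id_iw_i\le An,\qquad\#\{i\ge2:d_i=0\}\ge n/A.\tag{13}$$
In type $\varrho<\infty$ we also have, in probability,
$$\sigma^{-2}\sum_{i\ge2}d_i(d_i-1)\to1,\qquad\sigma^{-2}\sum_{i\ge2}\frac{x_i^2d_i}{4(d_i+1)}\to1.\tag{14}$$

*Proof.* For the independent variables, (12) and the last part of (13) fail with probability $O(n^{-2})$, by Bernstein's inequality and (10). Conditioning costs a factor $O(\sqrt n)$.

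The identity preceding (9) gives
$$\mathbb Ed_i^2=\frac{x_i^2}{4}\,\frac{\mathbb P(\sum\xi_j=N-1)}{\mathbb P(\sum\xi_j=N)}\le Cx_i^2.$$
Markov's inequality gives the first part of (13).

Under (12), bad faces have $x_i\le C\log n$. For faces of this size, (a) and Chernoff's bound give $\mathbb P(i\text{ bad})\le Ce^{-cx_i}$. Since $d_iw_i\le d_i+x_i^3\mathbf 1_{\{i\text{ bad}\}}$, Markov's inequality gives the second part of (13).

For the independent variables, both sums in (14) have mean $\sigma^2$, by (9). Their variances are at most $C\sum_{i\ge2}(1+x_i^4)=o(\sigma^4)$. Since $x_1=o(n)$, we can split $\{2,\dots,n\}$ into two sets to which (a) applies. Chebyshev's inequality on each set proves (14). ∎

Note that (12) implies
$$w_i\le C\log^2n,\qquad \frac{x_i}{d_i+1}\le C\log n,\qquad d_1=x_1/2+o(S).\tag{15}$$
In every type it also implies $\Delta:=\max_{i\ge2}d_i=o(S)$.

## 5. Trading a face for a tip

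Let $x^j$ be $x$ with its $j$-th entry removed.

**Proposition 4.** Fix $p\ge0$ and $q\ge1$. Let $j$ be uniform in $J=\{n-q+1,\dots,n\}$. There is a coupling of $G_p(x)$ and $G_{p+1}(x^j)$ with the following property, outside an event of probability at most $\sqrt{I_0(7)/q}+o(1)$. The first graph is obtained from the second by adding an arc of length $x_j/2$, which cuts off the face $j$ and shortens no distance.

*Proof.* Fix $j\in J$. Then $x^j$ is admissible, by (10). Call the last tip of $G'\in\mathcal G_{p+1}(x^j)$ the *new tip*.

**Location of the new tip.** Suppose it lies in face $i$. Erasing its edge leaves a face of perimeter $\ell<x_i$ with a marked boundary point. The erased edge has length $(x_i-\ell)/2$. So this event has mass
$$\frac12\int_0^{x_i}\ell\;\nu\big(\mathcal G_p(x^j\text{ with }x_i\text{ replaced by }\ell)\big)\,d\ell.$$
Integrating (2) term by term shows that its probability is $\mathbb Ed_i/N$, where the degrees are those of $G_{p+1}(x^j)$. By (b), the new tip lies in a face of $J$ with probability $o(1)$.

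**The surgery.** Suppose the new tip lies in a face $i$ with $x_i>x_j/2$. This holds whenever $i\notin J$. Starting from the tip, walk a distance $x_j/2$ along the boundary, keeping the face on the left. The endpoint $y$ is almost surely not a vertex, because above $\ell$ has a density and the marked point is uniform.

Draw an arc of length $x_j/2$ inside the face, from $y$ to the tip. The walk and the arc bound a new face of perimeter $x_j$, which we label $j$. The rest of face $i$ still has perimeter $x_i$. The tip now has degree two and is forgotten. No distance is shortened, since the arc is as long as the walk.

The resulting graph $G$ belongs to
$$E_j=\{\text{face }j\text{ has an edge of length}>x_j/2\}\subset\mathcal G_p(x).$$
Conversely, on $E_j$ this edge is unique, and its other side is a face $i\ne j$ with $x_i>x_j/2$. Orient it with face $j$ on its left. Deleting its initial open segment of length $x_j/2$ inverts the construction.

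**The surgery preserves $\nu$.** Let the walk length $a$ and the arc length $a'$ vary freely. Consider the graph in which both $y$ and the old tip are kept as vertices. Its edge lengths are related by unimodular linear maps to $(\ell^G,a')$ and to $(\ell^{G'},a,a')$. Moreover $P_j^G=a+a'$ and $P_i^G=P_i^{G'}-a+a'$. Hence
$$\delta(a'-\tfrac{x_j}2)\,\delta(P^G_j-x_j)\,\delta(P^G_i-x_i)=\delta(a'-\tfrac{x_j}2)\,\delta(a-\tfrac{x_j}2)\,\delta(P^{G'}_i-x_i),$$
which proves the claim.

**Second moment.** By (2) and Proposition 2,
$$\nu(\mathcal G_{p+1}(x^j))/\nu(\mathcal G_p(x))=\mathbb P(d_j=0).$$
By (b), $\mathbb P(E_j)=1/I_0(x_j)+o(1)$. Also, the law of $G_p(x)$ given $E_j$ is within $o(1)$, in total variation, of the result of the surgery on $G_{p+1}(x^j)$.

Let $l\in J\setminus\{j\}$ and $G\in E_j\cap E_l$. Then either the new tip of $G'$ lies in face $l$, or face $l$ still has an edge longer than $x_l/2$ in $G'$. Applying the first-moment estimate to $G_{p+1}(x^j)$ gives
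$$\mathbb P(E_j\cap E_l)\le\frac1{I_0(x_j)I_0(x_l)}+o(1).$$
So $Y=q^{-1}\sum_{j\in J}\mathbf 1_{E_j}/\mathbb P(E_j)$ has mean 1 and variance at most $I_0(7)/q+o(1)$.

Biasing the law of $G_p(x)$ by $Y$ gives the uniform mixture of its laws given $E_j$. The bias changes the law by at most $\mathbb E|Y-1|$ in total variation. This yields the coupling. ∎

On the good event of this coupling, the two graphs rescaled by $S^{-1/2}$ are at GHP distance $o(1)$.

## 6. The label process

In this section $p\ge1$. Root the tree at a uniform corner of face 1 and delete that vertex. Given the degrees, we obtain a uniform forest with $k=d_1+1$ trees on $M=n+p-2$ vertices. Tips have outdegree 0.

Let $T_j$ be the time at which the contour enters $v_j$, with $T_0=0$ and $T_M=\sum x_i$. Normalise $\Lambda(0)=0$, and call $\lambda_j=\Lambda(T_j)$ the *label* of $v_j$.

**Proposition 5.** Interpolate $T$ linearly. For every admissible sequence, the processes $S^{-1/2}\Lambda(T_{Ms})$ are tight in $C[0,1]$.

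In type $\varrho$, we have $\max_j|T_j/T_M-j/M|\to0$ in probability, and
$$Z_n(s):=\gamma^{-1}\Lambda(sT_M)\longrightarrow Z_s$$
in law in $C[0,1]$, jointly with (4) if $\varrho<\infty$. Jointly with these limits, the visit times of the $p-1$ tips other than $o$, divided by $T_M$, converge to independent uniform variables that are independent of $(X,Z)$.

By Lemma 3, it suffices to prove this for deterministic degrees satisfying (12) and (13) with a fixed $A$, and (14) in type $\varrho<\infty$. Constants may now depend on $A$.

### 6.1 Slots and chains

A *slot* is a pair $z=(u,\chi)$, where $u$ is a vertex of the forest and $1\le\chi\le d_u$. It is occupied by the $\chi$-th child of $u$. Put $r(z)=d_u-\chi$ and $w(z)=w_u$.

A *chain* is a sequence of slots, each of which, except the last, is occupied by the vertex of the next. The *line* of a vertex is the chain leading to it from the root of its tree. If $\underline W$ is the running minimum of $W$, then $v_j$ lies in tree number $1-\underline W_j$, and
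$$W_j-\underline W_j=\sum_{z\in\operatorname{line}(v_j)}r(z).$$
By (6) and (13),
$$\max_j|W_j+kj/M|=O_P(Q+\sqrt n),\qquad\max_j(W_j-\underline W_j)=O_P(Q+\sqrt n).\tag{16}$$
By mirror symmetry, the maximum over all lines of $\sum(\chi-1)$ is also $O_P(Q+\sqrt n)$.

Consider two maxima that are $l$ corners apart on a face $u$, and put $e=d_u+1$. Their height difference has the law of $Y=\frac{x_u}2(\zeta-\zeta')$, where $\zeta,\zeta'$ are independent $\mathrm{Beta}(l,e-l)$ variables. It is centred, and for $q\ge2$,
$$\operatorname{Var}Y=\frac{x_u^2\,l(e-l)}{2e^2(e+1)},\qquad\|Y\|_q^2\le C_q\big(\min(l,e-l)-1+w_u\big).\tag{17}$$
To check the inequality, write $\zeta=\Gamma_l/\Gamma_e$, where $\Gamma$ is a random walk with standard exponential steps. As $\zeta$ is independent of $\Gamma_e$,
$$\|\zeta-l/e\|_q\le e^{-1}\|\Gamma_l-(l/e)\Gamma_e\|_q\le C_q\sqrt l/e.$$
The same holds with $e-l$ in place of $l$ on the right. This settles faces that are not bad. For bad faces use $|Y|\le x_u$.

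In particular, the label increment across a slot has squared $L^q$ norm at most $C_q(\min(\chi-1,r)+w)$.

**Lemma 6.** There is $C_0$ such that, with probability tending to one, every chain satisfies
$$\sum w(z)\le C_0\,\#\{z:r(z)\ge1\}+\log^5n.\tag{18}$$

*Proof.* Fix $h$ slots at distinct vertices. Contracting a chain to one vertex shows that they form a chain, in the given order, with probability $(M-h)!/(M-1)!$. For any $f\ge0$, Maclaurin's inequality then gives
$$\mathbb E\sum_{\text{chains of length }h}\ \prod_{z\in\text{chain}}f(z)\le M\Big(\frac1M\sum_{\text{all slots}}f(z)\Big)^h.$$
Take $f=\exp(\theta(w-C_0\mathbf 1_{r\ge1}))$ with $\theta=\log^{-3}n$. There are $M-k$ slots. Exactly $M_0-k$ of them have $r\ge1$, where $M_0\ge n/A$ is the number of leaves. By (13) and (15),
$$\sum_zf(z)\le M-k+2\theta An-\tfrac12\theta C_0(M_0-k)\le M$$
if $C_0=4A^2$. So (18) fails with probability at most $M^2e^{-\log^2n}$. ∎

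A coordinate of a uniform point of the unit simplex in $\mathbb R^e$ exceeds $y<1$ with probability $(1-y)^{e-1}$. By (15) and a union bound, all ascents and descents are at most $C\log^2n$ with probability tending to one.

Between $T_j$ and $T_{j+1}$, the contour visits one corner for each slot of a chain on which $r=0$, and at most two other corners. Since $w\ge1$, Lemma 6 gives, with probability tending to one,
$$\max_j(T_{j+1}-T_j)\le C\log^7n.\tag{19}$$
As $\Lambda$ is 1-Lipschitz, it is enough to study the labels $\lambda_j$.

### 6.2 Tightness

Realise the depth-first order as a cyclic shift of a uniform ordering. Consider a window of length $\delta M\le4M$ in the periodic extension of that ordering, and put $K=S\sqrt\delta\ge1$.

Call a vertex *big* if $d_u>K$, and let $\kappa$ be the number of big vertices in the window. Let $\omega$ be the oscillation over the window of the walk with steps $y_u=(d_u-1)\mathbf 1_{d_u\le K}$. We have
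$$\|y\|_\infty\le K,\qquad\|y\|_2\le CS,\qquad\Big|\sum y_u\Big|\le k+AS^2/K,\qquad k\le CS.$$
There are at most $AS^2/K^2$ big vertices in all. So (5) gives $\|\omega\|_{16}\le CK$ and $\|\kappa\|_{16}\le C$. Hence the inequality
$$(\kappa+1)(\omega+1)\le aS\delta^{1/4}\tag{20}$$
fails with probability at most $Ca^{-8}\delta^2$.

For each power of two $h\le2M$, take the windows of length $2h$ starting at the multiples of $h$ in $[0,M)$. They all satisfy (20) with probability at least $1-Ca^{-8}$. Fix a forest for which this and (18) hold.

Let $0\le j<l<M$. One of these windows, of length at most $4(l-j)$, contains $v_j,\dots,v_{l-1}$. Between times $j$ and $l$, the walk $W$ never falls by more than $\omega$. On a stretch without big vertices, it never rises by more than $\omega$.

We split the path from $v_j$ to $v_l$, in the tree rooted at face 1, into two parts.

*First part.* If $v_j$ is an ancestor of $v_l$, this part is empty and we put $j'=j$. Otherwise, let $\chi<\chi'$ be the ranks of the children of the last common ancestor that lead to $v_j$ and to $v_l$. Let $v_{j'}$ be the second of these children. Summing over the chain from the first child to $v_j$,
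$$\sum r(z)+\chi'-\chi=W_j-W_{j'}\le\omega.$$

*Second part.* Let the path from $v_{j'}$ to $v_l$ have indices $j'=i_1<\dots<i_{h+1}=l$. Its $g$-th slot satisfies
$$r_g=W_{i_{g+1}}-W_{i_g},\qquad \chi_g-1=W_{i_g+1}-W_{i_{g+1}}\in[0,\omega].$$
The big vertices cut the window into at most $\kappa+1$ stretches. If $i_g,\dots,i_{g'}$ lie in one stretch, then
$$r_g+\dots+r_{g'}\le W_{i_{g'}+1}-W_{i_g}\le\omega.$$
At most $\kappa$ slots belong to big vertices. Therefore $\sum_g\min(\chi_g-1,r_g)$ and $\#\{g:r_g\ge1\}$ are both at most $2(\kappa+1)(\omega+1)$.

Given the forest, $\lambda_l-\lambda_j$ is a sum of independent centred increments, at most one for each vertex of the path. The Marcinkiewicz–Zygmund inequality, with (17), (18) and (20), gives
$$\|\lambda_l-\lambda_j\|_{16}^2\le C\big((\kappa+1)(\omega+1)+\log^5n\big)\le C_aS\Big(\frac{l-j}M\Big)^{1/4}.$$
The last step uses $S\ge\sqrt M$. Thus the sixteenth moment of $S^{-1/2}(\lambda_l-\lambda_j)$ is at most $C_a((l-j)/M)^2$. Kolmogorov's criterion and (19) prove tightness.

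### 6.3 The time change

From now on the sequence has type $\varrho$. The time $T_j$ equals $\sum_{i<j}x_{v_i}$ plus the time spent on face 1, up to an error of at most $\sum x_u$ over the line of $v_j$. Here tips have perimeter 0.

Since $x_u\le8(\chi-1)+8r+17w_u$, this error is uniformly $o_P(n)$, by (16) and (18). By (6), uniformly in $j$,
$$\sum_{i<j}x_{v_i}=\frac jM\sum_{i\ge2}x_i+o_P(n).$$

If $\varrho<\infty$, then $x_1=o(n)$. If $\varrho=\infty$, then $k\asymp S$, and (16) gives $-\underline W_j/k=j/M+o_P(1)$ uniformly. By the law of large numbers for the simplices of face 1, the time spent on that face is then $x_1j/M+o_P(n)$ uniformly. In both cases $\max_j|T_j/T_M-j/M|\to0$ in probability.

### 6.4 The variance along a line

Suppose $\varrho<\infty$. Let $\varphi(z)$ be the variance of the label increment across the slot $z$. By (17) and (14),
$$\sum_z\varphi(z)=\sum_{i\ge2}\frac{x_i^2d_i}{12(d_i+1)}\sim\frac{\sigma^2}3,\qquad\sum_zr(z)\sim\frac{\sigma^2}2.$$
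So $\psi=\varphi-\frac23r$ satisfies $\sum\psi=o(\sigma^2)$ and $\sum|\psi|=O(\sigma^2)$. Also $\max|\psi|\le C(\Delta+\log^2n)=o(\sigma)$. Hence $\sum\psi^2=o(\sigma^3)$.

**Lemma 7.** Let $z_1,\dots,z_H$ be the line of a uniform vertex $V$. Then
$$\max_{l\le H}\Big|\sum_{i\le l}\psi(z_i)\Big|=o_P(\sigma).$$

*Proof.* Let $R$ be the number of trees left after deleting $V$ and its ancestors. Summing over the line of $V$,
$$R\le k+\sum r+\sum(\chi-1)+\Delta=O_P(\sigma).$$
So we may restrict to $R\le a\sigma$, with $a$ fixed.

A prescribed vertex has a prescribed line of $h$ slots in exactly $kR(M-h-2)!$ forests, provided the $h+1$ vertices involved are distinct. Necessarily $h\le(1-c)M$, because a positive proportion of the vertices are leaves. Write $(M)_h=M!/(M-h)!$. Summing over the $M-h$ choices of the vertex gives
$$\mathbb P\big(\operatorname{line}(V)=(z_1,\dots,z_h),\ R\le a\sigma\big)\le\frac{Ca\sigma}{M\,(M)_h}.\tag{21}$$

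On this event $\sum r(z_i)\le a\sigma$. Maclaurin's inequality yields
$$\mathbb P(H=h,\ R\le a\sigma)\le\frac{Cae^a\sigma}M\Big(\frac1M\sum_ze^{-r(z)/\sigma}\Big)^h\le\frac{Cae^a\sigma}M\Big(1-\frac\sigma{5M}\Big)^h.$$
So we may also restrict to $H\le h_0=\lceil a'M/\sigma\rceil$, with $a'$ fixed.

As $h_0=O(\sqrt M)$, we have $(M)_h\ge cM^h$ for $h\le h_0$. Let $z'_1,z'_2,\dots$ be independent uniform slots. Summing (21) over $h\le h_0$, the restricted probability of a deviation larger than $\varepsilon\sigma$ is at most
$$C_{a,a'}\,\mathbb P\Big(\max_{l\le h_0}\Big|\sum_{i\le l}\psi(z'_i)\Big|>\varepsilon\sigma\Big).$$
There are $M-k\sim M$ slots. So the sum of $h_0$ terms has mean $o(\sigma)$ and variance $o(\sigma^2)$. Kolmogorov's maximal inequality finishes the proof. ∎

### 6.5 End of the proof of Proposition 5

By tightness and §6.3, it suffices to find the joint limit of the labels at finitely many indices $j_a=\lfloor MU_a\rfloor$, together with the independent uniform variables $U_a$. Write
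$$\lambda_{j_a}=\beta(-\underline W_{j_a})+Y_a,$$
where $\beta(i)$ is the label of the root of tree $i+1$. The process $\beta$ is independent of the forest and of the $Y_a$. It has the law of $\frac{x_1}2(\Gamma_i/\Gamma_k-\Gamma'_i/\Gamma'_k)$, where $\Gamma'$ is an independent copy of $\Gamma$.

If $\varrho>0$, then $k\sim x_1/2\to\infty$, and Donsker's theorem gives $x_1^{-1/2}\beta(\lfloor k\,\cdot\rfloor)\to b$. If $\varrho=0$, then $\beta(-\underline W_{j_a})=o_P(\gamma)$ by (17).

*Case $\varrho=\infty$.* By (16)–(18), the variance of $Y_a$ given the forest is $o_P(S)$. Since $-\underline W_{j_a}/k\to U_a$, we get $\lambda_{j_a}/\gamma\to b(U_a)$ jointly in $a$.

*Case $\varrho<\infty$.* Given the forest, the vector $(Y_a)$ is a sum of independent centred vectors, one for each ancestor. The sum of their fourth moments is at most
$$C(\Delta+\log^2n)\sum_a\sum_{z\in\operatorname{line}(v_{j_a})}\big(r(z)+w(z)\big)=o_P(\sigma^2).$$
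This is Lyapunov's condition at scale $\gamma$.

The conditional covariance of $Y_a$ and $Y_{a'}$ is the sum of $\varphi$ over the slots common to the two lines, up to $O(\Delta+\log^2n)$. The sum of $r$ over these slots is the minimum of $W-\underline W$ between $j_a$ and $j_{a'}$, up to $O(\Delta)$. By Lemma 7,
$$\gamma^{-2}\operatorname{Cov}(Y_a,Y_{a'}\mid\text{forest})=\sigma^{-1}\min_{[j_a,j_{a'}]}(W-\underline W)+o_P(1).$$
Also $x_1/\gamma^2\to3\varrho$. The central limit theorem and (4) now give the law of $(X,Z)$ described in §2.

*The tips.* Permuting the names of the leaves preserves the law of the forest, and changes neither $W$ nor $(\lambda_j)$. So, given these two processes, the positions of the tips are a uniform sample without replacement from the positions of the leaves. The leaf positions are asymptotically equidistributed, by (6) and (13). Together with §6.3, this completes the proof. ∎

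## 7. Proof of Theorem 1

The vector $x=tL$ is admissible, and $tG(L)$ has the law of $G_0(x)$.

### 7.1 Graphs with many tips

Let $x$ be any admissible sequence of type $\varrho$, and let $p\ge2$. In $G_p(x)$, put
$$D_n(s,s')=\gamma^{-1}\operatorname{dist}\big(\pi(sT_M),\pi(s'T_M)\big).$$
By (8) and Proposition 5, the $D_n$ are tight in $C([0,1]^2)$. Take a joint subsequential limit $(X,Z,D,\alpha_1,\dots,\alpha_{p-1})$, where the $\alpha_i$ are the limiting times of the tips and $X$ is omitted if $\varrho=\infty$. By Skorokhod's theorem we may assume almost sure convergence.

**We claim that $D\le D^*$.** Clearly $D$ is a pseudometric and $D\le d_Z$. This proves the claim for $\varrho=\infty$.

For $\varrho<\infty$, we must show that $D(s,s')=0$ when $s<s'$ and $X_s=X_{s'}=\min_{[s,s']}X$. The local minima of $X$ have distinct values. Splitting the interval once if necessary, we may assume that $X>X_s$ on $(s,s')$.

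Fix a small $\eta>0$, and choose $\varepsilon>0$ such that $X>X_s+2\varepsilon$ on $[s+\eta,s'-\eta]$. Let $j$ be the last index before $M(s+s')/2$ with $W_j\le\sigma(X_s+\varepsilon)$. Let $\tau$ be the first later index with $W_\tau=W_j-1$.

Since $\Delta=o(\sigma)$, we have $W_j/\sigma\to X_s+\varepsilon$. So $j/M$ and $\tau/M$ are eventually within $2\eta$ of $s$ and $s'$ respectively. The contour enters the subtree of $v_j$ at time $T_j$ and leaves it at a time in $[T_{\tau-1},T_\tau]$. The map $\pi$ takes the same value at these two times. Letting $n\to\infty$ and then $\eta\to0$ proves the claim.

**Re-rooting.** Let $U$ be an independent uniform variable. Given the graph, $\pi(UT_M)$ is distributed according to the length measure. Exchanging the name of $o$ with that of another tip preserves the law of the graph. By (8), (3) and Proposition 5,
$$D(\alpha_i,U)\overset{\rm law}=Z_U-\min Z\overset{\rm law}=D^*(\alpha_i,U).$$
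Since $D\le D^*$ and both are continuous, $D(\alpha_i,\cdot)=D^*(\alpha_i,\cdot)$ almost surely. For all $s,s'$ and $i$, it follows that
$$D(s,s')\ge D^*(\alpha_i,s')-D^*(\alpha_i,s)\ge D^*(s,s')-2D^*(\alpha_i,s).$$
Therefore
$$\|D-D^*\|_\infty\le2\varepsilon_p,\qquad\varepsilon_p:=\sup_s\min_iD^*(\alpha_i,s).\tag{22}$$
The law of $\varepsilon_p$ depends only on $p$ and $\varrho$. The $\alpha_i$ are independent uniform points, so $\varepsilon_p\to0$ in probability as $p\to\infty$.

### 7.2 Removing the tips: parts 2 and 3

Fix $\varrho$ and a bounded function $F$ that is Lipschitz for the GHP distance. Define
$$\Theta_p=\sup\ \limsup_{n}\big|\mathbb EF(\gamma^{-1}G_p(x))-\mathbb EF(\mathbf B_\varrho)\big|,$$
where the supremum is over all admissible sequences of type $\varrho$.

The GHP distance between two quotients of $([0,1],\mathrm{Leb})$ is at most a constant times the uniform distance between their pseudometrics. So (22) gives
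$$\Theta_p\le C_F\,\mathbb E\min(1,\varepsilon_p)\longrightarrow0\qquad(p\to\infty).$$

Removing one of the $q$ smallest faces preserves admissibility and type, and multiplies $\gamma$ by $1+o(1)$. This factor is harmless, because the rescaled diameters of graphs with a tip are tight. Proposition 4 therefore gives
$$\Theta_p\le\Theta_{p+1}+C_Fq^{-1/2}\qquad\text{for all }p\ge0,\ q\ge1.$$
Hence $\Theta_0\le\Theta_1\le\Theta_2\le\cdots$, and so $\Theta_0=0$. This proves parts 2 and 3.

### 7.3 Part 1

By (8) and Proposition 5, the diameters and covering numbers of $S^{-1/2}G_1(x)$ are tight for every admissible sequence. So these spaces are GHP-tight.

For every $q$, Proposition 4 places the laws of $S^{-1/2}G_0(x)$ within Prokhorov distance $Cq^{-1/2}+o(1)$ of a tight sequence. They are thus totally bounded, hence tight. By (10), $\sqrt S/t\asymp(\|L\|_1\|L\|_2/n)^{1/2}$, which is the stated scale.

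For the diameter, pass to a subsequence along which either $x_1=o(S)$ or $x_1\ge cS$. In the first case the sequence has type 0, by (11), and part 2 applies.

In the second case, let $\Phi$ be the diameter of the boundary of face 1, measured in the whole graph. In $G_1(x^j)$, (8) shows that $\Phi$ is at least the range of $\beta$. Divided by $\sqrt{x_1}$, this range converges to the range of $b$, as in §6.5. The surgery changes $\Phi$ by $O(1)$. So Proposition 4 gives, in $G_0(x)$,
$$\lim_{\varepsilon\to0}\limsup_n\mathbb P(\Phi\le\varepsilon\sqrt S)=0.\tag{23}$$
This proves part 1.

### 7.4 Part 4

If $L_1/\|L\|_2\to0$, the sequence has type 0 and part 2 applies. The converse uses a deterministic fact.

**Lemma 8.** Suppose finite connected plane metric graphs $G_n$ converge, in the Gromov–Hausdorff sense, to a space homeomorphic to the 2-sphere. Then the largest diameter of a face boundary tends to zero.

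*Proof.* Embed all the spaces isometrically in one space, so that the convergence is Hausdorff. If the conclusion fails, then along a subsequence there are points $a_n,a'_n$ on a common face that converge to distinct points $a,a'$.

Draw $K_5$ minus one edge in the sphere, with $a,a'$ as the nonadjacent vertices. Divide it into five disjoint closed stars around the vertices and nine disjoint closed arcs joining them.

Each of these fourteen connected sets is a Hausdorff limit of connected subgraphs of subdivisions of $G_n$. To construct them, approximate a fine net by points of $G_n$ and join nearby points by geodesics. Include $a_n$ and $a_n'$, and use common approximations of the contact points.

For large $n$, two of these subgraphs meet exactly when their limits do. So a subdivision of $G_n$ has $K_5$ minus an edge as a minor, with $a_n,a_n'$ in the two nonadjacent branch sets. Adding an edge from $a_n$ to $a_n'$ through their common face gives a planar graph with a $K_5$ minor, which is impossible. ∎

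Suppose that some rescaling of $G(L)$ converges to $\mathbf B_0$, which is almost surely homeomorphic to the sphere [LP]. By Lemma 8 and the portmanteau theorem, $\Phi/\operatorname{diam}G_0(x)\to0$ in probability. Part 1 then gives $\Phi=o_P(\sqrt S)$. By (23), no subsequence can satisfy $x_1\ge cS$. Hence $L_1/\|L\|_2\to0$, and Theorem 1 is proved. ∎

## References

[AFL] M. Albenque, É. Fusy, T. Lehéricy, *Random cubic planar graphs converge to the Brownian sphere*, Electron. J. Probab. 28 (2023).

[Al] D. Aldous, *The continuum random tree III*, Ann. Probab. 21 (1993).

[BC] T. Budd, N. Curien, *Random punctured hyperbolic surfaces & the Brownian sphere*, arXiv:2508.18792.

[BDG] J. Bouttier, P. Di Francesco, E. Guitter, *Planar maps as labeled mobiles*, Electron. J. Combin. 11 (2004).

[BGM] J. Bouttier, E. Guitter, G. Miermont, *On quasi-polynomials counting planar tight maps*, arXiv:2203.14796.

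[BM] J. Bettinelli, G. Miermont, *Compact Brownian surfaces I. Brownian disks*, Probab. Theory Related Fields 167 (2017).

[BMZ] T. Budd, T. Meeusen, B. Zonneveld, *A tree bijection for the moduli space of genus-0 hyperbolic surfaces with boundaries*, arXiv:2512.09722.

[CED] S. Charbonnier, B. Eynard, F. David, *Large Strebel graphs and (3,2) Liouville CFT*, arXiv:1709.02709.

[H] W. Hoeffding, *Probability inequalities for sums of bounded random variables*, J. Amer. Statist. Assoc. 58 (1963).

[K] M. Kontsevich, *Intersection theory on the moduli space of curves and the matrix Airy function*, Comm. Math. Phys. 147 (1992).

[LG] J.-F. Le Gall, *Uniqueness and universality of the Brownian map*, Ann. Probab. 41 (2013).

[LP] J.-F. Le Gall, F. Paulin, *Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere*, Geom. Funct. Anal. 18 (2008).

[Ma] C. Marzouk, *On scaling limits of random trees and maps with a prescribed degree sequence*, Ann. H. Lebesgue 5 (2022); arXiv:1903.06138.

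[Mi] G. Miermont, *The Brownian map is the scaling limit of uniform random plane quadrangulations*, Acta Math. 210 (2013).

[MS] J. Miller, S. Sheffield, *Liouville quantum gravity and the Brownian map I, II*, Invent. Math. 219 (2020) and Ann. Probab. 49 (2021).

[P] J. Pitman, *Probabilistic bounds on the coefficients of polynomials with only real zeros*, J. Combin. Theory Ser. A 77 (1997).

[St] B. Stufler, *The scaling limit of random cubic planar graphs*, arXiv:2203.07306.

[Z] B. Zonneveld, *A tree bijection for cusp-less planar hyperbolic surfaces*, arXiv:2512.10673.
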